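\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gd}{\mathrm{gd}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\val}{val}
\renewcommand{\labelenumi}{\roman{enumi})}

\title{Nearby cycle cohomology of open Shimura varieties with $p$-torsion coefficients}
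\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compare the \'etale cohomology of a non-proper Shimura variety of Hodge type with the nearby cycle cohomology of its integral model at $p$, allowing $p$-torsion coefficients and arbitrary level at $p$. For such coefficients the nearby cycle cohomology can be infinite, so the known comparison theorems do not extend. We prove that, in every degree, the cohomology of the Shimura variety is the derived Hecke-finite part of the nearby cycle cohomology. As applications, we obtain an actual isomorphism in low degrees for smooth models, and we show that the good reduction locus has the same overconvergent de Rham cohomology as the whole Shimura variety.
\end{abstract}

\section{Introduction}

Much of what is known about the Galois action on the cohomology of Shimura varieties comes from their integral models. Let $\Sh_K$ be a Shimura variety of Hodge type of dimension $d$, attached to a reductive group $G$ and a small compact open subgroup $K\subset G(\A^\infty)$. Fix a place $v$ of the reflex field $E$, lying over a prime $p$. By normalization over a Siegel moduli scheme we obtain an integral model $\mathscr{S}$ of $\Sh_K$ at $v$. A smooth representation of $K$ on a finite $\Z/\ell^m\Z$-module defines a local system $\mathcal{L}$ on $\Sh_K$, and there is a natural map
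\begin{equation}\label{eq:map}
 R\Gamma(\Sh_K\otimes_E\overline{E}_v,\mathcal{L})\longrightarrow R\Gamma(\mathscr{S}_{\overline{v}},R\psi\mathcal{L}).
\end{equation}
The right hand side is called the nearby cycle cohomology. It is also the cohomology of the good reduction locus, the rigid-analytic open subspace of $\Sh_K$ over which the universal abelian variety has good reduction.

If $\mathscr{S}$ is proper, \eqref{eq:map} is an isomorphism for every $\ell$, including $\ell=p$. This is the starting point for studying the cohomology by local methods, both in the $\ell$-adic theory and in $p$-adic Hodge theory.

Suppose now that $\mathscr{S}$ is not proper. For $\ell\neq p$, Imai and Mieda \cite{IM11} studied the dual of \eqref{eq:map} in the PEL case, and proved that no supercuspidal representation of $G(\Q_p)$ contributes to its kernel or cokernel. They later treated Shimura varieties of preabelian type \cite{IM20}. Lan and Stroh \cite{LS1,LS2} showed that the map is in fact an isomorphism when good toroidal compactifications are available; see \cite{Wu} for the abelian type case.

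All these results exclude $\ell=p$, which is the case relevant to completed cohomology and integral $p$-adic Hodge theory. There is a real obstruction. If $\mathscr{S}$ is a modular curve of level prime to $p$, then $H^1(\mathscr{S}_{\overline{v}},R\psi\F_p)$ contains $H^1(\mathscr{S}_{\overline{v}},\F_p)$, and this group is infinite by Artin--Schreier theory. Thus the theorem of Lan and Stroh is false for $\ell=p$, and the admissibility on which \cite{IM11} relies fails as well.

Does the nearby cycle cohomology nevertheless determine the cohomology of the Shimura variety? We show that it does, provided that one remembers the Hecke action. Let $\Sigma$ be a finite set of good primes in the sense of Section \ref{subsec:Sh}; almost all primes are good. Let $\T_\Sigma$ be the spherical Hecke algebra at $\Sigma$ with coefficients in $\Z/\ell^m\Z$. Then \eqref{eq:map} lifts to the derived category of $\T_\Sigma$-modules. For a maximal ideal $\m\subset\T_\Sigma$, write $H^i_\m$ for local cohomology, that is, for the derived functors of $\m$-power torsion.

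\begin{thm}[Corollary \ref{cor:main}]\label{thm:intro}
Let $\ell$ be any prime, possibly equal to $p$. For every maximal ideal $\m$ of $\T_\Sigma$ and every $i\le\#\Sigma-2$, the map \eqref{eq:map} induces a $\Gal(\overline{E}_v/E_v)$-equivariant isomorphism
\[
 H^i(\Sh_K\otimes_E\overline{E}_v,\mathcal{L})_\m\cong H^i_\m\bigl(R\Gamma(\mathscr{S}_{\overline{v}},R\psi\mathcal{L})\bigr).
\]
\end{thm}

Taking $\#\Sigma\ge 2d+2$, we recover the whole cohomology of $\Sh_K$. No assumption is made on $\m$, on the prime $p$, on the ramification of $G$ at $p$, or on the level at $p$. If $\ell\neq p$, the nearby cycle cohomology is finite, and the theorem reduces to that of Lan and Stroh. On the $p$-adic side it has the following consequences.

\begin{thm}[Theorems \ref{thm:H1}, \ref{thm:low} and \ref{thm:dR}]\label{thm:intro2}\leavevmode
\begin{enumerate}
\item Let $\#\Sigma\ge 3$. The map \eqref{eq:map} identifies $H^1(\Sh_K\otimes_E\overline{E}_v,\mathcal{L})$ with the set of classes in $H^1(\mathscr{S}_{\overline{v}},R\psi\mathcal{L})$ which generate a finite $\T_\Sigma$-module.
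\item Assume that $\mathscr{S}$ is smooth, and let $c$ be the codimension of the boundary in the special fiber of its minimal compactification. For $\mathcal{L}=\Z/p^m\Z$, the map \eqref{eq:map} is an isomorphism in degrees at most $c-2$.
\item The de Rham cohomology of $\Sh_K$ is isomorphic, in all degrees, to the overconvergent de Rham cohomology of the good reduction locus.
\end{enumerate}
\end{thm}

Part ii) is an \'etale counterpart of Lan's higher Koecher principle for coherent cohomology \cite{Lan16}. Theorem \ref{thm:intro} may be viewed as a Koecher principle without restriction on the degree. Its formulation recalls Franke's description of automorphic forms as a derived finite part \cite{Franke}, although the proofs are unrelated.

The model for our argument is the classical fact that a Hecke eigenform on a modular curve cannot have a pole at a cusp. Following \cite{IM11}, we stratify the bad reduction locus by toric rank and use the toric part of the Tate module, but we take the Tate module at an auxiliary prime $q$. On each stratum it singles out parts of the Hecke correspondences, and these give operators $D_{q,n}$ which generalize the powers of $U_q$. They satisfy a linear recurrence over the spherical Hecke algebra, as in Andrianov's theory of parabolic Hecke rings \cite{Andrianov}. They also push the support of a cohomology class toward the boundary. We show that a class supported very near the boundary vanishes, even with $p$-torsion coefficients. Together these facts imply that each prime in $\Sigma$ adds at least one to the depth of the gap between the two cohomologies. No finiteness of the gap is needed.

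We treat only Shimura varieties of Hodge type. Also, for $\ell=p$ we make no statement about $H^i_c(\mathscr{S}_{\overline{v}},R\psi\mathcal{L})$; the compactly supported cohomology of $\Sh_K$ is obtained from Theorem \ref{thm:intro} by Poincar\'e duality on the generic fiber.

Section 2 contains the results from rigid geometry. In Section 3 we introduce the stratification and study the Hecke action on it. The main theorem is proved in Section 4, and Section 5 is devoted to applications.

\bigbreak
\noindent{\bfseries Notation}\quad
Let $C$ be the completion of $\overline{E}_v$. Rigid spaces over $C$ are regarded as adic spaces, and $(-)^\ad$ denotes analytification. Cohomology is taken in the \'etale topology. For an open subspace $U'\subset U$, we write $H^i(U,U';\mathcal{F})$ for the cohomology of $U$ with supports in $U\setminus U'$. A projective system of abelian groups is pro-zero if each of its terms receives a transition map which is zero. This property is stable under subquotients and extensions.

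\section{Rigid geometry near the boundary}\label{sec:rigid}

Let $Y$ be a reduced separated scheme of finite type over $C$, and $j\colon Y^0\hookrightarrow Y$ a smooth dense open subscheme. For an open subspace $U\subset Y^\ad$, put $\dot U=U\cap (Y^0)^\ad$.

\begin{defn}\label{defn:moderate}
A complex $\mathcal{F}$ of sheaves on $(Y^0)^\ad$, concentrated in non-negative degrees, is \emph{moderate} if it satisfies the following two conditions.
\begin{itemize}
\item[(A)] Let $U_1\supset U_2\supset\cdots\supset U_0$ be quasi-compact open subspaces of $Y^\ad$ such that every point of $\bigcap_{n\ge1}U_n$ has its maximal generalization in $U_0$. Then $\varinjlim_nH^i(\dot U_n,\mathcal{F})\cong H^i(\dot U_0,\mathcal{F})$ for all $i$.
\item[(B)] Let $Z\subset Y$ be a closed subscheme disjoint from $Y^0$, and $U\subset Y^\ad$ a quasi-compact open subspace. Then, for all $i$, the groups $H^i(\dot U,\dot U';\mathcal{F})$ form a pro-zero system as $U'$ runs through the quasi-compact open subspaces of $U\setminus Z^\ad$.
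\end{itemize}
\end{defn}

The aim of this section is the following.

\begin{prop}\label{prop:moderate}
Let $\mathcal{L}$ be a locally constant sheaf of finite abelian groups on $Y^0$. Then $\mathcal{L}^\ad$ is moderate.
\end{prop}

For $\rho\in\lvert C^\times\rvert$, let $\B_\rho$ be the closed disc of radius $\rho$. Put $\B=\B_1$ and $\B^*=\B\setminus\{0\}$, and let $A_\varepsilon\subset\B^*$ be the annulus $\varepsilon\le\lvert z\rvert\le1$. A closed disc is not acyclic for $p$-torsion coefficients, but the following weaker statement is enough for us.

\begin{lem}\label{lem:disc}
Let $S$ be a rigid space over $C$ and $M$ a finite abelian group. For every $i$, the system $H^i(S\times\B^*,S\times A_\varepsilon;M)$, $\varepsilon\to0$, is pro-zero.
\end{lem}

\begin{proof}
We may assume that $M=\mu_\ell$ for a prime $\ell$. Let $f_\rho\colon S\times\B_\rho\to S$ be the projection. By \cite[Proposition 2.6.1]{Huber}, a stalk of $R^bf_{\rho*}\mu_\ell$ is the cohomology of a closed disc over $\Spa(k,k^+)$, where $k$ is complete and algebraically closed. After rescaling the coordinate, \cite[Theorem 3.2.1]{Huber} identifies it with $H^b(\Spec k\langle z\rangle,\mu_\ell)$. The same theorem, applied to $k[z]$, expresses it as an inductive limit of cohomology groups of affine curves over $k$. Hence it vanishes for $b\ge2$. It equals $\mu_\ell$ for $b=0$, and $k\langle z\rangle^\times\otimes\Z/\ell\Z$ for $b=1$.

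A unit of $k\langle z\rangle$ has the form $a(1+zh)$ with $a\in k^\times$ and $\lvert h\rvert<1$. By the binomial series, it is an $\ell$-th power on the disc of radius $\lvert p\rvert^2$. Thus $R^1f_{\rho'*}\mu_\ell\to R^1f_{\rho*}\mu_\ell$ is zero if $\rho\le\lvert p\rvert^2\rho'$. Since the zero section gives a decomposition
\[
 H^i(S\times\B_\rho,\mu_\ell)=H^i(S,\mu_\ell)\oplus H^{i-1}(S,R^1f_{\rho*}\mu_\ell),
\]
we get $H^i(S\times\A^{1,\ad},\mu_\ell)=H^i(S,\mu_\ell)$ by passing to the limit. It follows that the system $H^i(S\times\A^{1,\ad},S\times\B_\rho;\mu_\ell)$, $\rho\to\infty$, is pro-zero. By excision and the substitution $z\mapsto z^{-1}$, this is the system in the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moderate}]
First we prove (A). As $C$ has characteristic $0$, \cite[Theorem 3.8.1]{Huber} applies to all torsion coefficients. It gives $H^i(\dot U,\mathcal{L}^\ad)=H^i(U,\mathcal{G})$ with $\mathcal{G}=(Rj_*\mathcal{L})^\ad$. Let $U_\infty=\bigcap_{n\ge1}U_n$, regarded as a pseudo-adic space. Then $\varinjlim_nH^i(U_n,\mathcal{G})=H^i(U_\infty,\mathcal{G})$ by \cite[\S 2.4]{Huber}. Consider the strict localization $\Spa(k,k^+)$ at a point of $U_\infty$. The cohomology sheaves of $\mathcal{G}$ are constant on it, because they come from $Y$. The inverse image of $U_0$ is a non-empty quasi-compact open subset, hence is again strictly local. Therefore $\mathcal{G}\to R\iota_*\iota^*\mathcal{G}$ is an isomorphism on $U_\infty$, where $\iota\colon U_0\hookrightarrow U_\infty$ is the inclusion. This proves (A).

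Next we prove (B). The assertion is unchanged by a proper modification of $Y$ which is an isomorphism over $Y^0$. So we may assume that $Y$ is smooth, that $D=Y\setminus Y^0$ is a strict normal crossings divisor, and that $Z$ is a union of components of $D$.

It suffices to treat the members $U$ of some basis of the topology. Indeed, cover a general $U$ by finitely many such members and consider the \v Cech spectral sequence. In total degree $i$ it involves the $i$-th cohomology of these members and the lower cohomology of their intersections. We can thus conclude by induction on $i$.

Suppose that $\mathcal{L}$ is constant. By Kiehl's tubular neighborhood theorem \cite[Theorem 1.18]{Kiehl}, we may assume that $U=S\times\B^k$, where $D$ and $Z$ are defined by $z_1\cdots z_k$ and $z_1\cdots z_s$ respectively. Put $\Omega^a_\varepsilon=S\times A_\varepsilon^a\times(\B^*)^{k-a}$. Then $\dot U=\Omega^0_\varepsilon$, and the spaces $\Omega^s_\varepsilon$ are cofinal among the $\dot U'$. It is enough to show that $H^i(\Omega^{a-1}_\varepsilon,\Omega^a_\varepsilon;\mathcal{L}^\ad)$ is pro-zero for $1\le a\le s$. Factor the transition map from $\varepsilon'$ to $\varepsilon$ by shrinking the first $a-1$ annuli and then the $a$-th one. For fixed $\varepsilon$ and small $\varepsilon'$, the second map is zero by Lemma \ref{lem:disc}.

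For a general $\mathcal{L}$ we may work Zariski locally on $Y$. By Abhyankar's lemma, there is then a finite covering $Y'\to Y$ which is Galois \'etale over $Y^0$ and trivializes $\mathcal{L}$, such that $Y'$ is smooth and the reduced inverse image of $D$ is a strict normal crossings divisor. The Hochschild--Serre spectral sequence reduces us to the constant case on $Y'$.
\end{proof}

\section{Shimura varieties of Hodge type}

\subsection{Notation for Shimura varieties}\label{subsec:Sh}

Fix an embedding of our Shimura datum into the Siegel datum of a symplectic space $V$ over $\Q$. We assume that $V$ has a self-dual lattice $L$ such that $K$ stabilizes $L\otimes\widehat{\Z}$ and acts trivially on $L/n_0L$, for some $n_0\ge3$ prime to $p$. By Zarhin's trick this can be arranged for any level at $p$, if the level away from $p$ is small enough. Write $V_q=V\otimes\Q_q$ and $L_q=L\otimes\Z_q$.

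Let $\mathscr{A}$ be the Siegel moduli scheme of level $n_0$ over the ring of integers $\mathcal{O}_v$ of $E_v$. Let $\mathscr{A}^*$ be its minimal compactification and $\pi\colon\mathscr{A}^{\mathrm{tor}}\to\mathscr{A}^*$ a smooth toroidal compactification \cite{FC}. The toric rank of the semi-abelian scheme over $\mathscr{A}^{\mathrm{tor}}$ is constant on the fibers of $\pi$. It defines open subschemes $\mathscr{A}^*_{\le r}$ and reduced closed subschemes $\mathscr{A}^*_{\ge r}$ of $\mathscr{A}^*$.

We have a finite morphism $\Sh_K\otimes_EE_v\to\mathscr{A}\otimes E_v$. Let $\mathscr{S}$ and $\mathscr{S}^*$ be the normalizations of $\mathscr{A}$ and $\mathscr{A}^*$ in $\Sh_K\otimes_EE_v$. We apply Section \ref{sec:rigid} to $Y=\mathscr{S}^*\otimes C$ and $Y^0=\Sh_K\otimes_EC$, and put $X=(Y^0)^\ad$. Let $U_{\le r}\subset Y^\ad$ be the quasi-compact open subspace of points which specialize into $\mathscr{A}^*_{\le r}$, and put $X_{\le r}=\dot U_{\le r}$. The good reduction locus is $X^\gd=X_{\le0}$, and $X_{\le r}=X$ for large $r$. By \cite[Theorems 3.8.1 and 3.5.13]{Huber}, the map \eqref{eq:map} is identified with the restriction map
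\begin{equation}\label{eq:res}
 R\Gamma(X,\mathcal{L}^\ad)\longrightarrow R\Gamma(X^\gd,\mathcal{L}^\ad).
\end{equation}

Our coefficient ring $\Lambda$ will be either $\Z/\ell^m\Z$ or $C$. A prime $q\nmid pn_0$ is \emph{good} if it is invertible in $\Lambda$ and $K=K^qK_q$ with $K_q$ hyperspecial. When a local system $\mathcal{L}$ is given, we also require $K_q$ to act trivially on the representation defining it.

Fix a finite set $\Sigma$ of good primes, and put $G_\Sigma=\prod_{q\in\Sigma}G(\Q_q)$ and $K_\Sigma=\prod_{q\in\Sigma}K_q$. Replacing $K_\Sigma$ by its open subgroups, we obtain a tower $\widetilde X$ of finite \'etale coverings of $X$, with a right action of $G_\Sigma$. A point of $\widetilde X$ means a compatible system of points. The inverse images $\widetilde X_{\le r}$ of the $X_{\le r}$ are $G_\Sigma$-stable, since prime-to-$p$ Hecke correspondences extend to $\mathscr{A}^*$ and preserve the toric rank \cite[\S 7.2.5]{Lan13}.

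\subsection{Degeneration on a stratum}\label{subsec:stratum}

Fix $r\ge1$, and let $\mathcal{I}$ be the ideal of $\mathscr{A}^*_{\ge r}$. For a rational number $a\ge0$, let $U(a)\subset U_{\le r}$ be the locus where $\lvert f\rvert\ge\lvert p\rvert^a$ for some local section $f$ of $\mathcal{I}$. It is a quasi-compact open subspace, and $U(0)=U_{\le r-1}$. The union of all the $U(a)$ is $U_{\le r}\setminus Z^\ad$, where $Z\subset Y$ is the inverse image of $\mathscr{A}^*_{\ge r}$.

For $x\in X_{\le r}$, let $k$ be a completed algebraic closure of the residue field at the maximal generalization of $x$, with valuation normalized by $\val(p)=1$. We obtain a morphism $\Spec k^\circ\to\mathscr{A}^{\mathrm{tor}}$, and hence a semi-abelian scheme over $k^\circ$ with principally polarized generic fiber $A_x$. Let $\delta(x)\ge0$ be the valuation of the pull-back of $\mathcal{I}$ to $k^\circ$. Then
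\begin{equation}\label{eq:delta}
 \{\delta>a\}\subset X_{\le r}\setminus U(a)\subset\{\delta\ge a\}.
\end{equation}
Put $X_r=\{\delta>0\}$. This is the complement in $X_{\le r}$ of the closure of $U(0)$, so it is open. It consists of the points for which the reduction of $A_x$ has toric rank $r$. Its inverse image $\widetilde X_r$ is $G_\Sigma$-stable.

For $x\in X_r$, let $\Xi_x\cong\Z^r$ be the character group of the toric part of this reduction. The valuation of the period pairing is a positive definite real quadratic form $b_x$ on $\Xi_x$.

\begin{defn}
For $x\in X_r$, put $\mu(x)=\min\{b_x(y)\mid y\in\Xi_x,\ y\neq0\}$.
\end{defn}

\begin{lem}\label{lem:compare}
There is a constant $B\ge1$ such that $B^{-1}\delta\le\mu\le B\delta$ on $X_r$.
\end{lem}

\begin{proof}
We use the description of the boundary in \cite[Chapter IV, Theorems 5.7 and 6.7]{FC}. The closed point of $\Spec k^\circ$ maps to the stratum of $\mathscr{A}^{\mathrm{tor}}$ attached to a cone spanned by positive semi-definite rational forms $b_1,\ldots,b_s$ on $\Xi_x$. If $z_1,\ldots,z_s$ are \'etale local equations of the corresponding boundary divisors, then $b_x=\sum_ia_ib_i$ with $a_i=\val(z_i)>0$. Only finitely many data $(\Xi_x,b_1,\ldots,b_s)$ occur up to isomorphism.

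Call a subset $J\subset\{1,\ldots,s\}$ definite if $b_J=\sum_{i\in J}b_i$ is positive definite, and put
\[
 \delta'=\max_{J\ \mathrm{definite}}\ \min_{i\in J}a_i.
\]
The reduced ideal $\mathcal{J}$ of $\pi^{-1}(\mathscr{A}^*_{\ge r})$ is locally the intersection of the ideals $(z_i)_{i\in J}$ for definite $J$, and it contains their product. So its valuation lies between $\delta'$ and $2^s\delta'$. The ideal generated by $\mathcal{I}$ lies between $\mathcal{J}$ and a fixed power of $\mathcal{J}$. Thus $\delta(x)$ and $\delta'$ agree up to a bounded factor.

It remains to compare $\delta'$ and $\mu(x)$. We have $b_x\ge\delta'b_J$ for some definite $J$, which bounds $\mu(x)/\delta'$ from below. On the other hand, $J_0=\{i\mid a_i>\delta'\}$ is not definite. Hence there is a non-zero $y\in\Xi_x$ with $b_i(y)=0$ for all $i\in J_0$, and we can take $y$ from a finite list. Then $\mu(x)\le b_x(y)\le\delta'\sum_ib_i(y)$, which gives the upper bound.
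\end{proof}

Let $q\in\Sigma$. The toric part of the semi-abelian scheme over the rank $r$ locus of the special fiber of $\mathscr{A}^{\mathrm{tor}}$ lifts to the formal completion along this locus. Its $q^n$-torsion gives a locally constant subsheaf of the $q^n$-torsion of the universal abelian scheme over $X_r$; this is the construction of \cite[\S 2.2, \S 3.3]{IM11}. By means of the level structure $V_q\cong V_qA_x$, we obtain a continuous map $x\mapsto W_x$ from $\widetilde X_r$ to the Grassmannian of $r$-dimensional subspaces of $V_q$. As isogenies respect toric parts, we have $W_{xg}=g^{-1}W_x$ for $g\in G(\Q_q)$, and $W_x$ is invariant under the other factors of $G_\Sigma$.

Let $\mathcal{W}$ be the set of $r$-dimensional subspaces $N(V_q)$, where $N\in\Lie G_{\Q_q}$ satisfies $N^2=0$ on $V_q$.

\begin{lem}\label{lem:W}\leavevmode
\begin{enumerate}
\item For $W\in\mathcal{W}$, there is a cocharacter $\nu$ of the derived group of $G_{\Q_q}$ which acts on $W$ with weight $1$, and whose associated parabolic subgroup is the stabilizer of $W$. The set $\mathcal{W}$ is a finite union of $K_q$-orbits.
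\item We have $W_x\in\mathcal{W}$ for every $x\in\widetilde X_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $W=N(V_q)$. By the Jacobson--Morozov theorem, $N$ comes from a homomorphism $\mathrm{SL}_2\to G_{\Q_q}$. Let $\nu$ be its restriction to the diagonal torus. As $N^2=0$, the weights of $\nu$ on $V_q$ belong to $\{1,0,-1\}$, and the associated filtration is $W\subset W^\perp\subset V_q$. This gives the first assertion. There are finitely many nilpotent $G(\Q_q)$-orbits, and $K_q$ is transitive on each $G(\Q_q)$-orbit in $\mathcal{W}$ by the Iwasawa decomposition. This proves i).

In particular $\mathcal{W}$ is closed. By density, it suffices to prove ii) when $x$ lies over a point of $\Sh_K$ defined over a finite extension of $E_v$. The Galois action on $V_qA_x$ then takes values in $K_q$, so its monodromy operator $N$ lies in $\Lie G_{\Q_q}$. By \cite[Expos\'e IX]{SGA7}, we have $N^2=0$, and the image of $N$ is the toric part.
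\end{proof}

\begin{lem}\label{lem:scale}\leavevmode
\begin{enumerate}
\item For fixed $g\in G_\Sigma$, the ratio $\mu(xg)/\mu(x)$ is bounded above and below by positive constants on $\widetilde X_r$.
\item Let $x\in\widetilde X_r$, and let $g\in G(\Q_q)$ have similitude factor in $\Z_q^\times$. If $W_x\cap gL_q=q^n(W_x\cap L_q)$, then $\mu(xg)=q^{-2n}\mu(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a quasi-isogeny $A_{xg}\to A_x$ which identifies the Tate module of $A_{xg}$ with the translate by $g$ of that of $A_x$. It respects the polarizations up to a positive rational factor depending only on $g$. Hence it identifies $\Xi_{xg}\otimes\Q$ with $\Xi_x\otimes\Q$, and $b_{xg}$ with $b_x$ up to such a factor. Each of the two lattices contains a multiple of the other by an integer depending only on $g$. This proves i).

In ii) the factor is $1$. The toric part of $T_qA_x$ is $\mathrm{Hom}(\Xi_x,\Z_q(1))$, so the hypothesis means that $\Xi_{xg}=q^{-n}\Xi_x$.
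\end{proof}

\subsection{Partial Hecke correspondences}

For a compactly supported function $f$ on $G(\Q_q)/K_q$ and a compactly supported $K_q$-bi-invariant function $a$, put $(f*a)(h)=\sum_{g\in G(\Q_q)/K_q}f(g)a(g^{-1}h)$.

\begin{prop}\label{prop:partial}
There are finite subsets $\mathcal{C}_n(W)\subset G(\Q_q)/K_q$, for $W\in\mathcal{W}$ and $n\ge0$, with the following properties.
\begin{enumerate}
\item $\mathcal{C}_0(W)=\{K_q\}$. The map $W\mapsto\mathcal{C}_n(W)$ is locally constant and $K_q$-equivariant.
\item If $gK_q\in\mathcal{C}_n(W)$, then the similitude factor of $g$ is a unit and $W\cap gL_q=q^n(W\cap L_q)$.
\item There are $a_0,\ldots,a_e\in C_c(K_q\backslash G(\Q_q)/K_q,\Z[1/q])$, with $a_0=1_{K_q}$, such that
\[
 \sum_{j=0}^e1_{\mathcal{C}_{n+j}(W)}*a_j=0\qquad\text{for all $W\in\mathcal{W}$ and $n\ge0$.}
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may treat each $K_q$-orbit in $\mathcal{W}$ separately. Indeed, the orbits are open and closed, and for iii) we can take the product of the polynomials $\sum_ja_jT^j$ attached to the various orbits.

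Fix a Borel subgroup of the reductive $\Z_q$-model defining $K_q$, and a maximal split torus in it. Let $I\subset K_q$ be the corresponding Iwahori subgroup. Choose $W_0$ in the orbit so that the cocharacter $\nu$ of Lemma \ref{lem:W} is a dominant cocharacter of this torus. Let $P$ be the stabilizer of $W_0$, let $N_0$ be the intersection of its unipotent radical with $K_q$, and put $t=\nu(q)$. For $k\in K_q$, define
\[
 \mathcal{C}_n(kW_0)=kN_0t^nK_q/K_q.
\]
This is well defined, since $N_0t^nK_q$ is stable under left multiplication by $P(\Q_q)\cap K_q$. Property i) is clear. Property ii) holds because $t$ acts on $W_0$ by the scalar $q$ and $N_0$ preserves $W_0\cap L_q$.

For iii), consider the Iwahori--Hecke algebra $\mathcal{H}$ over $\Z[1/q]$, with product $*_I$, and put $u=1_{ItI}$. By the Iwahori--Matsumoto relations, $u$ is invertible and $u^n=1_{It^nI}$. The algebra $\mathcal{H}$ is finite over its center, by a theorem of Bernstein; see \cite{Vigneras} for integral coefficients. So $u^{-1}$ is integral over the center. We obtain central elements $z_0=1,z_1,\ldots,z_e$ such that $\sum_ju^{n+j}*_Iz_j=0$ for all $n\ge0$.

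Put $a_j=z_j*_I1_{K_q}=1_{K_q}*_Iz_j$, which is $K_q$-bi-invariant. By the Iwahori decomposition, both $It^nI/I$ and $\mathcal{C}_n(W_0)$ are represented by the elements $yt^n$ with $y\in N_0/t^nN_0t^{-n}$. Therefore $u^n*_Ia_j=1_{\mathcal{C}_n(W_0)}*a_j$. This gives iii) for $W_0$, and we conclude by left translation.
\end{proof}

\section{Cohomology of Shimura varieties}

\subsection{Hecke action and the main theorem}

Put $\T_q=C_c(K_q\backslash G(\Q_q)/K_q,\Lambda)$ and $\T_\Sigma=\bigotimes_{q\in\Sigma}\T_q$. These are finitely generated commutative $\Lambda$-algebras.

An equivariant sheaf is a system of sheaves of $\Lambda$-modules on the members of the tower $\widetilde X$, together with compatible isomorphisms under pull-back along the transition maps and the action of $G_\Sigma$. For example, $\mathcal{L}^\ad$ is equivariant. Equivariant sheaves form a Grothendieck category. The forgetful functor to sheaves on $X$ is exact. Its left adjoint is the direct sum, over $K_\Sigma\backslash G_\Sigma/K_\Sigma$, of the functors defined by the finite \'etale Hecke correspondences, and is also exact. Hence the forgetful functor preserves injective objects.

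Let $\mathcal{F}$ be a complex of equivariant sheaves in non-negative degrees, and $\mathcal{F}\to\mathcal{K}^\bullet$ an injective resolution. The sections of $\mathcal{K}^\bullet$ over $X_{\le r}$ are the $K_\Sigma$-invariants in a complex of smooth $G_\Sigma$-representations, so they form a complex of $\T_\Sigma$-modules. In this way $R\Gamma(X,\mathcal{F})$, $R\Gamma(X^\gd,\mathcal{F})$ and
\[
 Q(\mathcal{F})=\Ker\bigl(\Gamma(X,\mathcal{K}^\bullet)\longrightarrow\Gamma(X^\gd,\mathcal{K}^\bullet)\bigr)
\]become objects of $D^+(\T_\Sigma)$. They fit into a distinguished triangle
\begin{equation}\label{eq:triangle}
 Q(\mathcal{F})\longrightarrow R\Gamma(X,\mathcal{F})\longrightarrow R\Gamma(X^\gd,\mathcal{F})\xrightarrow{+1}.
\end{equation}

\begin{thm}\label{thm:main}
Assume that $\mathcal{F}$ is moderate as a complex on $X$. Then, for every maximal ideal $\m$ of $\T_\Sigma$, we have $H^i_\m(Q(\mathcal{F}))=0$ for $i<\#\Sigma$.
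\end{thm}

Before giving the proof, we derive two corollaries.

\begin{cor}\label{cor:main}
The natural map
\[
 H^i(\Sh_K\otimes_E\overline{E}_v,\mathcal{L})_\m\longrightarrow H^i_\m\bigl(R\Gamma(\mathscr{S}_{\overline{v}},R\psi\mathcal{L})\bigr)
\]
is $\Gal(\overline{E}_v/E_v)$-equivariant. It is bijective for $i\le\#\Sigma-2$ and injective for $i=\#\Sigma-1$.
\end{cor}

\begin{proof}
The sheaf $\mathcal{L}^\ad$ is moderate by Proposition \ref{prop:moderate}. The groups $H^i(X,\mathcal{L}^\ad)$ are finite, so the local cohomology of $R\Gamma(X,\mathcal{L}^\ad)$ at $\m$ is its localization at $\m$. Now apply $H^*_\m$ to \eqref{eq:triangle} and use \eqref{eq:res}. Galois equivariance follows by transport of structure.
\end{proof}

\begin{rem}
Local cohomology commutes with filtered inductive limits, and $\Sigma$ does not depend on the level at $p$. Thus Corollary \ref{cor:main} passes to infinite level at $p$. In particular, it computes the mod $p$ completed cohomology from the good reduction locus.
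\end{rem}

Call an element of a $\T_\Sigma$-module \emph{Hecke-finite} if the submodule it generates has finite length over $\Lambda$.

\begin{cor}\label{cor:finite}
Let $\mathcal{F}$ be as in Theorem \ref{thm:main}, and let $0\le a\le\#\Sigma-2$. Assume that $H^i(X,\mathcal{F})$ has finite length over $\Lambda$ for all $i$, and that $H^i(X^\gd,\mathcal{F})$ has finite length for $i<a$. Then $H^i(X,\mathcal{F})\to H^i(X^\gd,\mathcal{F})$ is bijective for $i<a$. For $i=a$ it is injective, and its image is the set of Hecke-finite classes.
\end{cor}

\begin{proof}
Write $Q=Q(\mathcal{F})$. Suppose that $i\le a+1$ and $H^j(Q)=0$ for $j<i$. Then $H^0_\m(H^i(Q))=H^i_\m(Q)=0$ for all $\m$, so $H^i(Q)$ has no non-zero Hecke-finite element. By \eqref{eq:triangle}, $H^i(Q)$ has finite length for $i\le a$. It follows by induction that $H^i(Q)=0$ for $i\le a$, and that $H^{a+1}(Q)$ has no non-zero Hecke-finite element. The long exact sequence of \eqref{eq:triangle} now gives the result.
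\end{proof}

\subsection{Proof of the main theorem}

We begin with an algebraic lemma.

\begin{lem}\label{lem:depth}
Let $M$ be a $\T_\Sigma$-module. Suppose that, for each $q\in\Sigma$, we are given $\Lambda$-linear endomorphisms $D_{q,n}$ $(n\ge0)$ of $M$ with the following properties.
\begin{itemize}
\item[(a)] $D_{q,0}$ is the identity, and $D_{q,n}$ commutes with $\T_{q'}$ for $q'\neq q$.
\item[(b)] There are $a_1,\ldots,a_e\in\T_q$ such that $D_{q,n}+\sum_{j=1}^eD_{q,n+j}\circ a_j=0$ for all $n\ge0$.
\item[(c)] Each element of $M$ is killed by $D_{q,n}$ for all sufficiently large $n$.
\end{itemize}
Then $H^i_\m(M)=0$ for every maximal ideal $\m$ and every $i<\#\Sigma$.
\end{lem}

\begin{proof}
Put $\m_q=\m\cap\T_q$. For $\Sigma'\subset\Sigma$, let $\mathfrak{a}(\Sigma')$ be the ideal generated by the $\m_q$ with $q\in\Sigma'$. We show by induction on $s=\#\Sigma'$ that $R\Gamma_{\mathfrak{a}(\Sigma')}(M)$ lies in degrees at least $s$. This suffices, since $R\Gamma_\m=R\Gamma_\m\circ R\Gamma_{\mathfrak{a}(\Sigma)}$.

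Let $q\notin\Sigma'$ and $M'=H^s_{\mathfrak{a}(\Sigma')}(M)$. To pass from $\Sigma'$ to $\Sigma'\cup\{q\}$, we must show that $H^0_{\m_q}(M')=0$. The module $M'$ is computed by the \v Cech complex of $M$ for generators of $\mathfrak{a}(\Sigma')$ chosen in the algebras $\T_{q'}$ with $q'\in\Sigma'$. By (a), the operators $D_{q,n}$ act on this complex, and hence on $M'$. They still satisfy (b) and (c) there.

An $\m_q$-power torsion element of $M'$ generates a $\T_q$-submodule $M''$ which has finite length over $\Lambda$, by the Nullstellensatz. By (c), $D_{q,n}M''=0$ for all large $n$. By (b) and descending induction, this holds for all $n\ge0$. Thus $M''=D_{q,0}M''=0$.
\end{proof}

For $r\ge1$, put
\[
 Q_r=\Ker\bigl(\Gamma(X_{\le r},\mathcal{K}^\bullet)\longrightarrow\Gamma(X_{\le r-1},\mathcal{K}^\bullet)\bigr).
\]

\begin{prop}\label{prop:operators}
If $\mathcal{F}$ is moderate, then each $H^i(Q_r)$ carries endomorphisms $D_{q,n}$ as in Lemma \ref{lem:depth}.
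\end{prop}

\begin{proof}
We use the notation of Section \ref{subsec:stratum}. Let $Q'_r\subset Q_r$ be the subcomplex of sections which vanish on $\dot U(a)$ for some $a>0$. A point of $\bigcap_{a>0}U(a)$ has its maximal generalization in $U(0)$. Hence condition (A) shows that $Q'_r\to Q_r$ is a quasi-isomorphism.

By \eqref{eq:delta} and Lemma \ref{lem:compare}, restriction to $X_r$ identifies $Q'_r$ with the complex of sections of $\mathcal{K}^\bullet$ over $X_r$ on whose support $\mu$ is bounded away from $0$. By Lemma \ref{lem:scale} i), it is stable under $\T_\Sigma$.

Fix $q\in\Sigma$. For $g\in G(\Q_q)/K_q$, let $\chi_{n,g}$ be the characteristic function of
\[
 \{x\in\widetilde X_r\mid g\in\mathcal{C}_n(W_x)\}.
\]
Since $\mathcal{W}$ is compact and $\mathcal{C}_n$ is locally constant, these functions come from locally constant functions at a finite level of the tower, and only finitely many of them are non-zero for fixed $n$. For a section $s$ of $\mathcal{K}^\bullet$ over $X_r$, define
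\[
 D_{q,n}s=\sum_{g\in G(\Q_q)/K_q}\chi_{n,g}\cdot gs,
\]
where $gs$ is the pull-back of $s$ under $x\mapsto xg$. We have $\mathcal{C}_n(W_{xk})=k^{-1}\mathcal{C}_n(W_x)$ for $k\in K_q$, and $W_x$ is invariant under the factors of $G_\Sigma$ away from $q$. Therefore $D_{q,n}s$ is again a section over $X_r$, and $D_{q,n}$ commutes with $\T_{q'}$ for $q'\neq q$. It also commutes with the differential, and $D_{q,0}$ is the identity. This is (a).

For $a\in\T_q$, on the locus where $\mathcal{C}_n(W_x)$ equals a given set $\mathcal{C}$, we have
\[
 D_{q,n}(as)=\sum_{g\in G(\Q_q)/K_q}(1_{\mathcal{C}}*a)(g)\cdot gs.
\]
Thus (b) follows from Proposition \ref{prop:partial} iii).

Now suppose that $s$ is supported in $\{\mu\ge\varepsilon\}$ with $\varepsilon>0$. If $x\in\widetilde X_r$ lies over the support of $D_{q,n}s$, then $\mu(xg)\ge\varepsilon$ for some $g\in\mathcal{C}_n(W_x)$. By Proposition \ref{prop:partial} ii) and Lemma \ref{lem:scale} ii), we get
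\begin{equation}\label{eq:support}
 \operatorname{supp}(D_{q,n}s)\subset\{\mu\ge q^{2n}\varepsilon\}.
\end{equation}
In particular $D_{q,n}$ preserves $Q'_r$, and so it acts on $H^i(Q_r)$.

It remains to prove (c). The subspaces $U(a)$ are cofinal among the quasi-compact open subspaces of $U_{\le r}\setminus Z^\ad$. By condition (B), there is $a>0$ such that
\[
 H^i(X_{\le r},\dot U(a);\mathcal{F})\longrightarrow H^i(X_{\le r},\dot U(0);\mathcal{F})=H^i(Q_r)
\]
is zero. Let $s\in Q'_r$ be a cocycle of degree $i$. By \eqref{eq:support}, Lemma \ref{lem:compare} and \eqref{eq:delta}, the cocycle $D_{q,n}s$ vanishes on $\dot U(a)$ for all large $n$. Its class then lies in the image of the map above, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As the terms of $\mathcal{K}^\bullet$ are injective, $Q(\mathcal{F})$ has a finite $\T_\Sigma$-stable filtration with graded pieces $Q_r$, $r\ge1$. By Proposition \ref{prop:operators} and Lemma \ref{lem:depth}, we have $H^a_\m(H^b(Q_r))=0$ for $a<\#\Sigma$. Since $H^b(Q_r)=0$ for $b<0$, the spectral sequence
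\[
 H^a_\m\bigl(H^b(Q_r)\bigr)\Longrightarrow H^{a+b}_\m(Q_r)
\]
gives $H^i_\m(Q_r)=0$ for $i<\#\Sigma$. The theorem follows.
\end{proof}

\section{Applications}

\subsection{Torsion coefficients in low degrees}

First we characterize the algebraic classes in degree one.

\begin{thm}\label{thm:H1}
The map \eqref{eq:map} is an isomorphism on $H^0$. If $\#\Sigma\ge3$, it identifies $H^1(\Sh_K\otimes_E\overline{E}_v,\mathcal{L})$ with the set of Hecke-finite classes in $H^1(\mathscr{S}_{\overline{v}},R\psi\mathcal{L})$.
\end{thm}

\begin{proof}
The space $X^\gd$ is quasi-compact, so $H^0(X^\gd,\mathcal{L}^\ad)$ is finite. Apply Corollary \ref{cor:finite} with $a=1$.
\end{proof}

For example, an \'etale $\Z/p\Z$-torsor on the good reduction locus extends to an algebraic torsor on the Shimura variety if and only if its class is Hecke-finite.

\begin{rem}
If $\ell\neq p$, then $R\psi\mathcal{L}$ is constructible, so Corollary \ref{cor:finite} shows that \eqref{eq:map} is an isomorphism. By duality, so is the map between compactly supported cohomology groups. This is the theorem of Lan and Stroh \cite{LS1} for our models.
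\end{rem}

For the next theorem, assume that $\mathscr{S}$ is not proper and put $c=d-\dim(\mathscr{S}^*_v\setminus\mathscr{S}_v)$. For the Siegel moduli scheme of genus $g$, we have $c=g$.

\begin{thm}\label{thm:low}
Assume that $\mathscr{S}$ is smooth over $\mathcal{O}_v$. Then
\[
 H^i(\Sh_K\otimes_E\overline{E}_v,\Z/p^m\Z)\longrightarrow H^i(\mathscr{S}_{\overline{v}},R\psi\,\Z/p^m\Z)
\]
is bijective for $i\le c-2$ and injective for $i=c-1$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:finite} and d\'evissage, it suffices to show that $H^i(X^\gd,\F_p)$ is finite for $i\le c-2$. Let $\kappa$ be the residue field of $\mathcal{O}_v$. Grothendieck's finiteness theorem \cite[Expos\'e VIII, Corollaire 2.3]{SGA2} shows that the direct images of a vector bundle along $\mathscr{S}_v\hookrightarrow\mathscr{S}^*_v$ are coherent in degrees at most $c-2$. Hence $H^i(\mathscr{S}_v,\Omega^j)$ is finite-dimensional for $i\le c-2$ and all $j$.

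Let $M$ be the derived reduction modulo $p$ of the prismatic cohomology \cite{BS} of the $p$-adic completion of $\mathscr{S}$, relative to a Breuil--Kisin prism. It is a derived $u$-complete complex over $\kappa[[u]]$. By the Hodge--Tate comparison, $M\otimes^L\kappa$ has a finite filtration with graded pieces $R\Gamma(\mathscr{S}_v,\Omega^j)[-j]$. For $i\le c-2$, the derived complete module $H^i(M)$ is thus finite modulo $u$, and hence finitely generated.

Let $M'$ be the derived completed base change of $M$ to $\mathcal{O}_{C^\flat}$. The module $\mathcal{O}_{C^\flat}$ is topologically free over $\kappa[[u]]$, and a direct sum of derived complete modules has zero $u$-adic Tate module. So this base change is exact on derived complete modules. In particular, $H^i(M')[1/u]$ is finite-dimensional over $C^\flat$ for $i\le c-2$.

By the \'etale comparison \cite[Theorem 9.1]{BS}, $R\Gamma(X^\gd,\F_p)$ is the fiber of $\varphi-1$ on $M'[1/u]$. On a finite-dimensional $C^\flat$-vector space with a Frobenius-semilinear endomorphism $\varphi$, the map $\varphi-1$ is surjective with finite kernel. This gives the required finiteness.
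\end{proof}

\subsection{De Rham cohomology}

Here $\Lambda=C$, and $\mathscr{S}$ is again arbitrary. We write $H^i_{\dR,\dagger}$ for the overconvergent de Rham cohomology of smooth rigid spaces over $C$. We use the following properties of it; see \cite{GK02,GK04,Vezzani}.
\begin{itemize}
\item It is the cohomology of a complex $\mathcal{F}_\dR$ of sheaves, in non-negative degrees, on the big \'etale site of smooth rigid spaces. It is invariant under $S\times\B\to S$, and has Gysin sequences for smooth divisors.
\item It is finite-dimensional for quasi-compact separated spaces. For the analytification of a smooth variety it is the algebraic de Rham cohomology \cite{Kiehl}.
\item If $U$ is a quasi-compact open subspace of a smooth proper space, then $H^i_{\dR,\dagger}(U)$ is the inductive limit of the de Rham cohomology of the open neighborhoods of its closure $\overline U$.
\end{itemize}

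\begin{thm}\label{thm:dR}
For every $i$, restriction is an isomorphism
\[
 H^i_\dR(\Sh_K\otimes_EC)\cong H^i_{\dR,\dagger}(X^\gd).
\]
\end{thm}

\begin{proof}
Being defined on the big site, $\mathcal{F}_\dR$ gives an equivariant complex for every $\Sigma$. By Corollary \ref{cor:finite}, we have only to check that it is moderate. As before, we may replace $Y$ by a smooth proper variety with strict normal crossings boundary.

Lemma \ref{lem:disc} holds for $\mathcal{F}_\dR$, because the relative cohomology of $(S\times\A^{1,\ad},S\times\B_\rho)$ vanishes by homotopy invariance. Hence the proof of (B) for constant sheaves applies without change.

For (A), the Gysin sequences reduce us to the same assertion on the closed strata of the boundary and on $Y$ itself, each taken with empty boundary. The hypothesis of (A) gives $\bigcap_{n\ge1}\overline U_n=\overline U_0$. By quasi-compactness, every open neighborhood of $\overline U_0$ contains some $\overline U_n$. The third property above now gives (A).
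\end{proof}

\begin{thebibliography}{SGA7}

\bibitem[And87]{Andrianov}
A.~N.~Andrianov, \emph{Quadratic forms and Hecke operators}, Grundlehren Math. Wiss. 286, Springer, 1987.

\bibitem[BS22]{BS}
B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. (2) \textbf{196} (2022), 1135--1275.

\bibitem[FC90]{FC}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Ergeb. Math. Grenzgeb. (3) 22, Springer, 1990.

\bibitem[Fra98]{Franke}
J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 181--279.

\bibitem[GK02]{GK02}
E.~Grosse-Kl\"onne, \emph{Finiteness of de Rham cohomology in rigid analysis}, Duke Math. J. \textbf{113} (2002), 57--91.

\bibitem[GK04]{GK04}
E.~Grosse-Kl\"onne, \emph{De Rham cohomology of rigid spaces}, Math. Z. \textbf{247} (2004), 223--240.

\bibitem[Hub96]{Huber}
R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

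\bibitem[IM11]{IM11}
N.~Imai and Y.~Mieda, \emph{Compactly supported cohomology and nearby cycle cohomology of open Shimura varieties of PEL type}, preprint, 2011.

\bibitem[IM20]{IM20}
N.~Imai and Y.~Mieda, \emph{Potentially good reduction loci of Shimura varieties}, Tunis. J. Math. \textbf{2} (2020), 399--454.

\bibitem[Kie67]{Kiehl}
R.~Kiehl, \emph{Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper}, Publ. Math. IH\'ES \textbf{33} (1967), 5--20.

\bibitem[Lan13]{Lan13}
K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, London Math. Soc. Monographs 36, Princeton University Press, 2013.

\bibitem[Lan16]{Lan16}
K.-W.~Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. \textbf{23} (2016), 163--199.

\bibitem[LS18a]{LS1}
K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. \textbf{154} (2018), 80--119.

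\bibitem[LS18b]{LS2}
K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves, II}, Cohomology of arithmetic groups, Springer Proc. Math. Stat. 245, Springer, 2018, 83--106.

\bibitem[SGA2]{SGA2}
A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[SGA7]{SGA7}
A.~Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[Vez18]{Vezzani}
A.~Vezzani, \emph{The Monsky--Washnitzer and the overconvergent realizations}, Int. Math. Res. Not. (2018), 3443--3489.

\bibitem[Vig14]{Vigneras}
M.-F.~Vign\'eras, \emph{The pro-$p$ Iwahori Hecke algebra of a reductive $p$-adic group II}, M\"unster J. Math. \textbf{7} (2014), 363--379.

\bibitem[Wu25]{Wu}
P.~Wu, \emph{Arithmetic compactifications of integral models of Shimura varieties of abelian type}, preprint, 2025.

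\end{thebibliography}

\end{document}
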